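\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Finite-time blow-up for a quasilinear wave equation with monotone wave speed in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quasilinear wave equation
\[
  u_{tt}=c(u)^2\Delta u,\qquad (t,x)\in(0,T)\times\R^d,
\]
where \(c\) is uniformly positive, bounded and nondecreasing, and
\(\theta^2c''(\theta)\) is bounded. For \(d=1\), Sugiyama recently proved that
all smooth solutions are global. We prove that for \(d\geq4\) this fails for
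\emph{every} nonconstant \(c\) in this class: some smooth, compactly supported
initial data lead to blow-up in finite time. The equation remains uniformly
hyperbolic, and \(\sup c/\inf c\) may be arbitrarily close to one. The proof
combines the focusing of radial waves with an exponential compression of
characteristics, repeated on infinitely many scales.
\end{abstract}

\section{Introduction}

\subsection{Main theorem}

This paper is concerned with the equation
\begin{equation}\label{eq:main}
  u_{tt}=c(u)^2\Delta u,\qquad (t,x)\in(0,T)\times\R^d,
\end{equation}
for a real-valued function \(u\), together with the initial condition
\begin{equation}\label{eq:initial}
  u(0,x)=u_0(x),\qquad u_t(0,x)=u_1(x).
\end{equation}
Our hypotheses on the wave speed are
\begin{equation}\label{ass:c}
  c\in C^\infty(\R),\qquad 0<c_*:=\inf c\leq c^*:=\sup c<\infty,\qquad c'\geq0,
\end{equation}
and
\begin{equation}\label{ass:cpp}
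  \sup_{\theta\in\R}\theta^2|c''(\theta)|<\infty .
\end{equation}
They imply that \(c'\) is bounded. Hence, by Sugiyama's theorem \cite{S1}, all
data in \(H^{s+1}\times H^s\), \(s>1/2\), give global solutions when \(d=1\).
We show that no nonlinear equation of this class has that property when
\(d\geq4\).

\begin{theorem}\label{thm:main}
Let \(d\geq4\), and assume \eqref{ass:c} and \eqref{ass:cpp}. The problem
\eqref{eq:main}--\eqref{eq:initial} has a global smooth solution for all
\(u_0,u_1\in C_0^\infty(\R^d)\) if and only if \(c\) is constant. If \(c\) is
not constant, there are \(u_0,u_1\in C_0^\infty(\R^d)\) for which the maximal
existence time \(T^*\) is finite and
\begin{equation}\label{eq:blowup}
  \limsup_{t\uparrow T^*}
  \bigl(\|u_t(t)\|_{L^\infty}+\|\nabla u(t)\|_{L^\infty}\bigr)=\infty .
\end{equation}
\end{theorem}

We deduce this from the following construction.

\begin{theorem}\label{thm:cone}
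Let \(d=4\), and let \(c\) be nonconstant and satisfy \eqref{ass:c} and
\eqref{ass:cpp}. There are times \(t_j\uparrow T<\infty\) and a smooth radial
solution \(u\) of \eqref{eq:main}, defined on the union of its backward
characteristic cones with vertices \((t_j,0)\) and bases in \(\{t=0\}\), with
either one of the following properties.
\begin{enumerate}
\item[(i)] The initial data extend to radial functions in
\(C_0^\infty(\R^4)\), and
\[
  \liminf_{t\uparrow T}u(t,0)=-\infty,\qquad
  \limsup_{t\uparrow T}u(t,0)=+\infty .
\]
\item[(ii)] The initial data extend to \(H^{k+1}(\R^4)\times H^k(\R^4)\), where
\(k\) is any integer fixed in advance, \(u\) is bounded, and \(u(t,0)\) has no
limit as \(t\uparrow T\).
\end{enumerate}
\end{theorem}

Condition \eqref{ass:cpp} only restricts the behavior of \(c\) at infinity.
The theorems apply to the three explicit speeds listed in \cite{S1}, namely
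\[
  c_0+\delta\tanh\theta,\qquad
  c_-+\frac{c_+-c_-}{1+e^{-\theta}},\qquad
  c_0+\delta\arctan\theta,
\]
however small \(\delta\) or \(c_+-c_-\) is. Nonincreasing speeds are covered
by the substitution \(u\mapsto-u\).

\subsection{Known results}

For \(d=1\), equation \eqref{eq:main} is the member \(\lambda=0\) of the family
\[
  u_{tt}=c(u)^2u_{xx}+\lambda c(u)c'(u)u_x^2,\qquad 0\leq\lambda\leq2,
\]
of Glassey, Hunter and Zheng \cite{GHZ2}. For \(\lambda>0\), gradient blow-up
is driven by a Riccati term; see \cite{GHZ} for \(\lambda=1\), and \cite{S2}
and its references for the other values. This term is absent for
\(\lambda=0\), which led to the question in \cite{GHZ2} whether all smooth
solutions are then global. Sugiyama \cite{S1} proved that they are if \(c\)
satisfies \eqref{ass:c} and has bounded derivative.

For \(d=3\), equation \eqref{eq:main} is the basic scalar example that violates
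the null condition and still has global small solutions. This was proved by
Lindblad \cite{L1} for radial data, and by Alinhac \cite{A} and Lindblad
\cite{L2} in general. For \(d\geq4\), small solutions are global by the work of
H\"ormander \cite{H}. For \(d=2\) and cubic nonlinearities, see Yu \cite{Y}.

Two kinds of breakdown are known for closely related equations. Derivatives can
blow up if the speed also depends on \(u_t\), as shown by Ding, Witt and Yin
\cite{DWY}. Hyperbolicity can be lost if \(c\) is allowed to vanish, as shown
by Speck \cite{Sp} for \(c(u)^2=(1+u)^P\), \(P=1,2\). Neither result applies to
\eqref{eq:main} under \eqref{ass:c}. To our knowledge, Theorem \ref{thm:main}
is the first blow-up result for this class. It may be compared with the recent
blow-up theorems for supercritical defocusing wave equations in dimensions
\(d\geq4\) \cite{CIP,SWZ}, which start from self-similar profiles. Our
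construction uses no such profile.

The dimensions \(d=2,3\) are not settled here. We also do not claim that the
vertex \((T,0)\) in Theorem \ref{thm:cone} is the first singular point of the
solution with extended data. We only use that \(T^*\leq T\).

\subsection{Strategy of the proof and the idea of the amplification}

This subsection is informal. Let \(d=4\) and \(r=|x|\). Consider an incoming
radial wave which, at distance \(\delta\) from the origin, has width \(\delta\)
and gradient \(\delta^{-1}\). The gradient of an incoming wave varies like
\(r^{-3/2}\), so at \(r=1\) it was only \(\delta^{1/2}\). For the linear
equation the width at \(r=1\) is still \(\delta\), and a superposition of such
waves with \(\delta\to0\) does not have smooth data.

For \eqref{eq:main}, neighboring incoming characteristics are compressed by the
factor
\[
  \Lambda=\exp\int\partial_r\log c(u)\,dr .
\]
Since there is no Riccati term, compression changes the width of a wave but not
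the size of its gradient. If the total compression is \(\delta^{-1+\epsilon}\),
the wave had width \(\delta^\epsilon\) at \(r=1\), and the \(k\)-th derivative
of its gradient was of size \(\delta^{1/2-k\epsilon}\). The data are therefore
smooth if \(\epsilon\to0\) as \(\delta\to0\). In dimension \(d\) the exponent
\(1/2\) becomes \((d-3)/2\), which explains the restriction on \(d\).

The main point is to find a wave of size \(M\) that produces a compression
\(\Lambda\geq e^{M/C}\). For a large wave, \(c(u)\) is almost a step function,
with values \(c_*\) and \(c^*\) on the two sides of the zero set of \(u\). We
arrange that this zero set moves inward, for a short time, with a speed strictly
between \(c_*\) and \(c^*\). Characteristics then run into it from both sides
and converge at a rate of order \(M\). An energy inequality whose nonlinear term
has a good sign because \(c'\geq0\) gives bounds uniform in \(M\). Each such
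wave compresses all later ones, and the losses per step are only
\(e^{C\log^2M}\).

To obtain exact solutions, we prescribe \(u(t,0)\) and solve \eqref{eq:main}
with \(r\) as the evolution variable. Exchanging time and space in this way is
a classical device in control theory \cite{Li}. The idea of building a
singularity from infinitely many layers, each amplified by the earlier ones,
comes from the work of C\'ordoba, Mart\'{\i}nez-Zoroa and Zheng \cite{CMZ} on
fluid equations. The compression is an analogue of the blue-shift used by
Christodoulou \cite{C} in gravitational collapse.

\section{Preliminaries}

\subsection{Local well-posedness and blow-up criterion}

We use the following classical result \cite{HKM,T}.

\begin{proposition}\label{prop:local}
Assume \eqref{ass:c}, and let \(u_0,u_1\in C_0^\infty(\R^d)\). There are a
maximal \(T^*\in(0,\infty]\) and a unique solution of
\eqref{eq:main}--\eqref{eq:initial} that belongs to
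\(C^\infty([0,T^*);H^s(\R^d))\) for every \(s\). If \(T^*<\infty\), then
\eqref{eq:blowup} holds.
\end{proposition}

\subsection{Riemann variables}

Until the last subsection of the paper, \(d=4\), \(u=u(t,r)\) is radial, and
\(c\) is nonconstant. After rescaling \(t\), we may assume that
\[
  c_*=1,\qquad c^*=1/\nu,\qquad 0<\nu<1 .
\]
For \(0<\epsilon<1\), Taylor's formula and \eqref{ass:cpp} give
\(\epsilon|\theta|c'(\theta)\leq|c(\theta+\epsilon\theta)-c(\theta)|
+C\epsilon^2\). Since \(c\) has limits at \(\pm\infty\), it follows that
\begin{equation}\label{eq:tail}
  \theta c'(\theta)\to0\qquad(|\theta|\to\infty).
\end{equation}
Put \(n=1/c\) and \(b=c'/(2c^2)\). The equation becomes
\begin{equation}\label{eq:radial}
  u_{rr}+\frac3ru_r=n(u)^2u_{tt}.
\end{equation}
As in \cite{GHZ,S1}, let \(R=u_t+c(u)u_r\) and \(S=u_t-c(u)u_r\). We also set
\[
  \partial_\pm=\partial_r\pm n(u)\partial_t,\qquad
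  \omega=\partial_r\log c(u)=b(u)(R-S).
\]
Then \(\partial_+u=nR\), \(\partial_-u=-nS\), and
\begin{gather}
  \partial_-R=-\Bigl(\frac3{2r}+bS\Bigr)(R-S),\qquad
  \partial_+S=\Bigl(\frac3{2r}-bR\Bigr)(R-S),\label{eq:RS}\\
  [\partial_-,\partial_+]=-\omega(\partial_+-\partial_-).\label{eq:comm}
\end{gather}
Integral curves of \(\partial_-\) and \(\partial_+\) are called \emph{incoming}
and \emph{outgoing rays}. Both are parametrized by increasing \(r\), so incoming
rays are followed backward in time. The \emph{length} of a piece of a ray is the
increment of \(r\) along it. Since \(bS=-\frac12\partial_-\log c(u)\),
\begin{equation}\label{eq:bS}
  \Bigl|\int bS\,dr\Bigr|\leq\frac12\log\frac1\nu
  \qquad\text{on every piece of an incoming ray.}
\end{equation}

\subsection{The Cauchy problem in the radial direction}

We write \(\gamma_\alpha\) for the incoming ray starting from
\((t,r)=(\alpha,0)\), and \(\Omega_\alpha\) for the set of points on or before
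\(\gamma_\alpha\).

\begin{proposition}\label{prop:side}
Let \(A\in C^\infty(\R)\) be constant near \(-\infty\), and let
\(\alpha\in\R\). There are a maximal \(\rho\in(0,\infty]\) and a unique solution
of \eqref{eq:radial} in \(\Omega_\alpha\cap\{r<\rho\}\) which is smooth in
\((t,x)\) and satisfies \(u(t,0)=A(t)\). If \(\rho<\infty\), then \(|R|+|S|\) is
unbounded. In the triangle bounded by the axis, \(\gamma_\alpha\) and the
outgoing ray from \((\sigma,0)\), the solution depends only on
\(A|_{[\sigma,\alpha]}\).
\end{proposition}

\begin{proof}
For \(r>0\), \eqref{eq:radial} is a one-dimensional strictly hyperbolic equation
with evolution variable \(r\). Its continuation criterion is standard, so only
the start at \(r=0\) needs an argument. We may assume that \(A'\) has compact
support. Solve \eqref{eq:radial} with \((u,u_r)=(A,0)\) at \(r=\eps\), and put
\[
  E_k(r)=\sum_{l\leq k}\int_\R
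  \bigl\{(\partial_t^lu_r)^2+n^2(\partial_t^{l+1}u)^2\bigr\}\,dt .
\]
The term \(3u_r/r\) commutes with \(\partial_t\) and contributes a nonpositive
term to \(E_k'\). Hence \(E_k'\leq C_kE_k\), where \(C_k\) depends only on
\(k\) and the supremum norms of \(u,u_t,u_r\). These norms are controlled by
\(E_1\), so all \(E_k\) are bounded on an interval independent of \(\eps\). A
limit as \(\eps\to0\) satisfies \(u(t,0)=A(t)\) and
\begin{equation}\label{eq:ur}
  u_r(t,r)=r^{-3}\int_0^rs^3\,(n^2u_{tt})(t,s)\,ds .
\end{equation}
Thus \(\Delta u=n(u)^2u_{tt}\) holds across \(x=0\), and every
\(\partial_t^ku\) is Lipschitz in \(x\). Repeated use of the Schauder estimates
gives smoothness. The first-order energy estimate for the difference of two
solutions, on the triangle, gives uniqueness and the last assertion.
\end{proof}

We call \(A\) the \emph{axis data}. By \eqref{eq:RS} we have the following
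maximum principle in \(\Omega_\alpha\):
\begin{equation}\label{eq:max}
  \sup_t\max\{|R|,|S|\}\ \text{is nonincreasing in \(r\) while }
  |bR|,|bS|\leq\frac3{2r}.
\end{equation}

\subsection{Estimates in a thin layer}

Let \(\gamma\) and \(\gamma'\) be incoming rays, with \(\gamma'\) the later one.
For \(x_0\leq x<x_1\), let \(\Sigma_x\) be the piece of outgoing ray which runs
from the point of \(\gamma\) with radius \(x\) to \(\gamma'\). Let \(W(x)\) be
its length. A subscript \(\gamma\) denotes the value at the initial point of
\(\Sigma_x\).

\begin{lemma}\label{lem:thin}
Suppose that \(|c'|+|c''|\leq B\) within distance \(1\) of the values of \(u\)
on \(\gamma\), and that for some \(N,\Lambda\geq1\)
\[
  x(|R_\gamma|+|S_\gamma|)\leq N,\qquad
  \exp\int_{x_0}^x\omega_\gamma\leq\Lambda\qquad(x_0\leq x<x_1).
\]
There is \(\eps_0=\eps_0(\nu,B)>0\) such that, if
\begin{equation}\label{eq:thin-hyp}
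  x_0\sup_{\Sigma_{x_0}}|R-R_\gamma|+N^3\Lambda\frac{W(x_0)}{x_0}\leq\eps_0,
\end{equation}
then on every \(\Sigma_x\)
\[
  W(x)\leq2\Lambda W(x_0)\leq x,\quad |u-u_\gamma|\leq1,\quad
  |R-R_\gamma|+|S-S_\gamma|\leq x_0^{1/2}x^{-3/2}.
\]
Moreover, the integral of \(\omega\,dr\) along any incoming ray from
\(\Sigma_{x_0}\) to \(\Sigma_x\) differs from \(\int_{x_0}^x\omega_\gamma\) by
at most \(1/2\).
\end{lemma}

\begin{proof}
Label each incoming ray by the radius \(y\) at which it crosses
\(\Sigma_{x_0}\), and use \((x,y)\) as coordinates. The fields
\(\partial_x=r_x\partial_-\) and \(\partial_y=r_y\partial_+\) commute, so
\eqref{eq:comm} gives
\begin{equation}\label{eq:rxy}
  r_{xy}=\omega r_xr_y,\qquad r_x=1\ \text{on }\gamma,\qquad
  r_y=1\ \text{on }\Sigma_{x_0}.
\end{equation}
By a continuity argument in \(r\), we may assume that
\(W(x)\leq4\Lambda W(x_0)\), \(|u-u_\gamma|\leq1\) and \(x(|R|+|S|)\leq3N\).
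Then \(\eta=W(x)/x\) satisfies \(N^3\eta\leq4\eps_0x_0/x\). Integration along
\(\Sigma_x\) yields
\[
  |u-u_\gamma|+|r_x-1|\leq CN\eta,\qquad |S-S_\gamma|\leq CN^2\eta/x .
\]
Inserting these bounds into the first equation of \eqref{eq:RS}, we find
\[
  \partial_x(R-R_\gamma)
  =-\Bigl(\frac3{2x}+b_\gamma S_\gamma\Bigr)(R-R_\gamma)
  +O\Bigl(\frac{N^3\eta}{x^2}\Bigr).
\]
By \eqref{eq:bS} and \eqref{eq:thin-hyp},
\[
  x^{3/2}|R-R_\gamma|\leq C\eps_0x_0^{1/2}
  +C\eps_0x_0\int_{x_0}^\infty z^{-3/2}\,dz\leq C\eps_0x_0^{1/2}.
\]
Hence \(|R-R_\gamma|\), \(|S-S_\gamma|\) and \(|\omega r_x-\omega_\gamma|\) are
all at most \(C\eps_0x_0^{1/2}x^{-3/2}\). The integral of this bound is
\(O(\eps_0)\). This proves the last assertion, and \eqref{eq:rxy} gives
\(r_y\leq e^{C\eps_0}\Lambda\). Since \(W=\int r_y\,dy\), all the assumed bounds
are improved when \(\eps_0\) is small.
\end{proof}

The proof at a given point uses the solution only at smaller radii. Thus these
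are a priori estimates, and with Proposition \ref{prop:side} they also give
existence in the layer.

\begin{corollary}\label{cor:far}
Suppose that \(u\) equals a constant \(\theta\) on and before \(\gamma\), and put
\(\mu=(1+|\theta|)/2\). There is \(\eps_1>0\), depending only on \(c\), such that
if
\[
  \mu^{-1}x_0\sup_{\Sigma_{x_0}}|R|+W(x_0)/x_0\leq\eps_1,
\]
then for all \(x\geq x_0\) we have \(W(x)\leq2W(x_0)\), \(|u-\theta|\leq\mu\) and
\[
  \mu^{-1}(|R|+|S|)+|\omega|\leq Cx_0^{1/2}r^{-3/2}.
\]
\end{corollary}

\begin{proof}
The function \(v=(u-\theta)/\mu\) solves the equation with speed
\(c(\theta+\mu v)\). By \eqref{ass:cpp} and \eqref{eq:tail}, the first two
derivatives of this speed are bounded on \(|v|\leq1\), uniformly in \(\theta\).
Apply Lemma \ref{lem:thin} with \(N=\Lambda=1\).
\end{proof}

\subsection{An energy estimate for large solutions}

Fix \(a\in C^\infty(\R)\), constant near \(-\infty\). Let \(u=M\phi_M\) be the
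solution with axis data \(Ma\), and put \(n_M(\theta)=n(M\theta)\). By
\eqref{eq:tail}, we can choose \(\kappa_M\to0\) so that
\begin{equation}\label{eq:kappa}
  \sup_{|\theta|\geq\kappa_M}|n_M'(\theta)|\to0\qquad(M\to\infty).
\end{equation}
Let \(\beta(r)=\frac\nu4\min\{r,2\}\), and consider the condition
\begin{equation}\label{eq:C}
  \partial_t\phi_M>0\quad\text{and}\quad
  \partial_r\phi_M+\beta\,\partial_t\phi_M\geq0
  \qquad\text{wherever }|\phi_M|\leq\kappa_M .
\end{equation}

\begin{lemma}\label{lem:energy}
Suppose that \eqref{eq:C} holds in \(\Omega_{\alpha_M}\cap\{r<\rho_M\}\), where
\(\alpha_M\) and \(\rho_M\) are bounded. Then, for large \(M\), the second
derivatives of \(\phi_M\) are bounded in \(L^\infty_rL^2_t\), and the first
derivatives are bounded in \(C^{1/2}\), uniformly in \(M\).
\end{lemma}

\begin{proof}
Write \(p=\partial_t\phi_M\), \(q=\partial_r\phi_M\) and \(n=n_M(\phi_M)\). Then
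\(p_{rr}+\frac3rp_r=\partial_t(n^2p_t)\). Multiplication by \(p_r+\beta p_t\)
gives
\begin{equation}\label{eq:energy}
  \partial_r\mathcal E-\partial_t\mathcal F
  =n\,n_M'(\phi_M)(q+\beta p)p_t^2-\frac3rp_r^2
  +\Bigl(\beta'-\frac{3\beta}r\Bigr)p_rp_t,
\end{equation}
where
\[
  \mathcal E=\tfrac12(p_r^2+n^2p_t^2)+\beta p_rp_t,\qquad
  \mathcal F=n^2p_rp_t+\tfrac\beta2(p_r^2+n^2p_t^2).
\]
Since \(\beta\leq n/2\), \(\mathcal E\) is comparable to \(p_r^2+p_t^2\). Let
\(E(r)\) be its integral in \(t\) over the section of \(\Omega_{\alpha_M}\). The
boundary term in \(E'\) is
\[
  \mathcal F-n\mathcal E=-\tfrac12(n-\beta)(p_r-np_t)^2\leq0 .
\]
Because \(n_M'\leq0\), the first term on the right of \eqref{eq:energy} is
nonpositive where \(|\phi_M|\leq\kappa_M\). Elsewhere we use \eqref{eq:kappa}.
The functions \(p,q\) vanish outside a fixed bounded set and \(q_t=p_r\), so
\(|p|+|q|\leq CE^{1/2}\). Therefore
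\[
  E'\leq CE+o(1)E^{3/2},\qquad E(0)\leq C,
\]
and \(E\) is bounded for large \(M\). By \eqref{eq:ur}, \(q/r\) is bounded in
\(L^\infty_rL^2_t\), and hence so is \(q_r=n^2p_t-3q/r\). The H\"older bound in
\(t\) follows from the Cauchy--Schwarz inequality. The bound between radii \(r\)
and \(r'\) follows by averaging over a time interval of length \(|r-r'|\).
\end{proof}

In this situation, after passing to a subsequence, the domains converge and
\(\phi_M\) converges in \(C^1\) to a function \(\phi\). It satisfies
\begin{equation}\label{eq:limit}
  \Delta\phi=\nu^2\phi_{tt}\ \text{in }\{\phi>0\},\qquad
  \Delta\phi=\phi_{tt}\ \text{in }\{\phi<0\}.
\end{equation}
Limits of incoming rays have slope \(dt/dr=-\nu\) in the first set and \(-1\) in
the second. In each set, \eqref{eq:RS} holds along rays with \(b=0\), where
\(R,S\) are formed with the corresponding constant speed. By continuity, this
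remains true for rays that are limits of rays in the set.

\section{Proof of the main theorem}

\subsection{Blocks}

Let \(L\geq2\) be a constant, to be fixed in Proposition \ref{prop:amp}. A
\emph{block of size} \(N\) is a smooth function \(A\), with \(A'\) supported in
\([-L,-1]\), such that the solution with axis data \(A\) exists in all of
\(\Omega_0\) and has the following properties.
\begin{itemize}
\item[(B1)] \(|u|\leq N\) and \(|R|+|S|\leq N(1+r)^{-3/2}\) in \(\Omega_0\).
\item[(B2)] Every outgoing ray has length at most \(N\) between
\(\gamma_{-L}\) and \(\gamma_0\).
\item[(B3)] \(\int\omega\,dr\geq-\log N\) on every piece of \(\gamma_0\).
\end{itemize}
We say that the block \emph{leads from} \(A(-L)\) \emph{to} \(A(0)\). Its
\emph{gain} is
\[
  \Lambda=\max\Bigl\{1,\ \exp\int_{\gamma_0}\omega\,dr\Bigr\}.
\]

\begin{lemma}\label{lem:step}
There are \(\zeta,C>0\), depending only on \(c\) and \(L\), such that whenever
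\(|\theta'-\theta|\leq\zeta(1+|\theta|)\), there is a block leading from
\(\theta\) to \(\theta'\) with size at most \(C(1+|\theta|)\) and gain at most
\(C\).
\end{lemma}

\begin{proof}
Take \(A=\theta+(\theta'-\theta)\chi\), where \(\chi\) is a fixed smooth function
with \(\chi=0\) for \(t\leq-L\) and \(\chi=1\) for \(t\geq-1\). Let \(\mu\) and
\(v\) be as in Corollary \ref{cor:far}, and fix
\(x_0\geq\max\{1,2/\eps_1\}L/\nu\). If \(\zeta\) is small, \eqref{eq:max} and a
continuity argument show that \(v\), \(R/\mu\), \(S/\mu\) and \(\omega\) are
\(O(\zeta)\) for \(r\leq2x_0\). In this range, \(\gamma_{-L}\) and \(\gamma_0\)
are at most \(2L\) apart in time. Outgoing rays therefore have length at most
\(L/\nu\) between them. Corollary \ref{cor:far} applies at \(x_0\) and gives
(B1), (B2) and \(|\omega|\leq C(1+r)^{-3/2}\).
\end{proof}

\subsection{Construction of the amplifying block}

The next proposition is the core of the proof.

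\begin{proposition}\label{prop:amp}
There are constants \(L,\lambda,C\) and an increasing unbounded sequence
\(\mathcal M\subset[2,\infty)\) such that, for each \(M\in\mathcal M\), there is
a block leading from \(-M/2\) to \(\lambda M\) with size at most \(CM\) and gain
at least \(e^{M/C}\).
\end{proposition}

\begin{proof}
We use a small parameter \(h>0\). Until \(h\) is fixed in Step 5, \(C\) and the
constants in \(O(\cdot)\) depend only on \(\nu\).

\medskip
\noindent\emph{Step 1. The axis data and two linear solutions.}
Put
\[
  \Theta=\frac2{1-\nu},\qquad C_\nu=\frac{2^{5/2}}{\pi\nu^{3/2}},\qquad
  \lambda=\frac{2\Theta}{C_\nu}h^{-3/2},\qquad \bar\alpha=\nu+h^3 .
\]
Choose \(a\in C^\infty(\R)\) such that
\[
\begin{array}{ll}
  a=-1/2\ \text{ on }(-\infty,-1-h], & a'\leq1\ \text{ on }[-1-h,-1],\\[2pt]
  a(t)=t\ \text{ on }[-1,\nu], & a'\geq0,\ a(t)\geq t\ \text{ on }[\nu,\nu+h^4],\\[2pt]
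  a=\lambda\ \text{ on }[\nu+h^4,\infty).
\end{array}
\]
Let \(\tilde a(t)=a(t)\) for \(t\leq0\) and \(\tilde a(t)=t\) for \(t\geq0\). The
functions
\[
  \phi^+=\frac2\pi\int_{-1}^1a(t+\nu rz)\sqrt{1-z^2}\,dz,\qquad
  \phi^-=\frac2\pi\int_{-1}^1\tilde a(t+rz)\sqrt{1-z^2}\,dz
\]
solve the first and the second equation in \eqref{eq:limit}, with axis data
\(a\) and \(\tilde a\). Their Riemann variables \(R^\pm,S^\pm\) are obtained by
replacing \(a,\tilde a\) by their derivatives and inserting the factor \(1+z\)
for \(R\) and \(1-z\) for \(S\). We record some consequences.

Since \(a(s)\geq s\) for \(s\leq\bar\alpha\), we have \(\phi^+\geq t\) for
\(t+\nu r\leq\bar\alpha\). Next, write \(\phi^-=\int\tilde a(s)w(s)\,ds\). If
\(t<0\) and \(t+r\leq1\), the weight \(w\) is supported in \(s\leq1\) and
satisfies \(w(-s)\geq w(s)\) for \(s\geq0\). So the interval \([-1,1]\) makes a
nonpositive contribution, while \(\tilde a\leq-1/4\) on \(s\leq-1\). If \(w\) has
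no mass in \(s<-1\), then \(\phi^-=t\). Hence
\begin{equation}\label{eq:neg}
\begin{aligned}
  &\phi^-<0\qquad(t<0,\ t+r\leq1),\\
  &\phi^-(1-r,r)\leq-\frac1{2\pi}\int_{-1}^{1-2/r}\sqrt{1-z^2}\,dz
  \qquad(r\geq1).
\end{aligned}
\end{equation}

On \(r=1\) we have \(|\nabla\phi^+|\leq C\) for \(0\leq t\leq h^3\) and
\(|\nabla\phi^-|\leq C\) for \(t\leq0\), where \(\nabla=(\partial_t,\partial_r)\).
More precisely, for \(0\leq t\leq h^3\),
\[
  R^+(t,1)=1+f(t)+O(h^3),\qquad
  f(t)=C_\nu\int_\nu^{\nu+t}a'(s)\sqrt{\nu+t-s}\,ds .
\]
The function \(f\) is nonnegative and nondecreasing, and
\begin{equation}\label{eq:f}
  f(3h^4)\leq C\sqrt h,\qquad \Theta\leq f(h^3)\leq2\Theta .
\end{equation}
For \(-1\leq t\leq0\) we have \(S^-(t,1)=1-g(t)\), where
\[
  g(t)=\frac2\pi\int_{-1}^{-1+|t|}
  \bigl(1-a'(t+z)\bigr)(1-z)^{3/2}(1+z)^{1/2}\,dz .
\]
The function \(1-a'\) is nonnegative on \((-\infty,-1]\), and it has integral
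\(\frac12+h\) over \([-1-h,-1]\). Therefore
\begin{equation}\label{eq:g}
  0\leq g(t)\leq C\sqrt{|t|},\qquad
  g(t)\geq C^{-1}\sqrt h\quad\text{for }-6h\leq t\leq-2h .
\end{equation}
In the same way,
\begin{equation}\label{eq:Sminus}
  S^-(1-r,r)\geq1-C\sqrt{r-1}\qquad(1\leq r\leq2).
\end{equation}

\medskip
\noindent\emph{Step 2. The limit \(M\to\infty\).}
Let \(M\phi_M\) be the solution with axis data \(Ma\) in
\(\Omega_{\bar\alpha}\). The function \(Mt\) solves \eqref{eq:radial} for every
\(c\). Hence \(\phi_M=t\) in the characteristic triangle over \([-1,\nu]\). As
\(M\to\infty\), this triangle converges to the triangle \(\mathcal T\) with
vertices \((-1,0)\), \((\nu,0)\) and \((0,1)\).

Let \(\rho_M\in(0,1+3h]\) be the supremum of the radii up to which \(\phi_M\)
exists and satisfies \eqref{eq:C}. By Lemma \ref{lem:energy} and Proposition
\ref{prop:side}, \(\phi_M\) exists slightly beyond \(\rho_M\). Along a
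subsequence, \(\rho_M\to\rho\) and \(\phi_M\to\phi\) in \(C^1\). If
\(\rho_M<1+3h\), some point of radius \(\rho_M\) is a limit of points where
\eqref{eq:C} fails. It lies outside a fixed neighborhood of the origin, because
\(\phi_M=t\) there. Passing to the limit, we obtain:
\begin{equation}\label{eq:stop}
\begin{gathered}
  \text{if }\rho<1+3h,\text{ then \(\phi\) has a zero on \(r=\rho\), other than \((0,0)\),}\\
  \text{at which }\phi_t\leq0\text{ or }\phi_r+\beta\phi_t\leq0 .
\end{gathered}
\end{equation}

We claim that \(\phi=\phi^\pm\) for \(\pm t\geq0\) and \(r\leq\min\{1,\rho\}\).
Suppose that this holds up to a radius \(r'<\min\{1,\rho\}\). Since \(\phi=t\) in
\(\mathcal T\), and \(\phi^\pm\) have the sign of \(t\), the function \(\phi\) has
the sign of \(t\) slightly beyond \(r'\). There \(\phi-\phi^\pm\) solves a linear
wave equation and vanishes near \(t=0\), so it is zero. This proves the claim.
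In particular \(\rho>1\), by \eqref{eq:stop}.

\medskip
\noindent\emph{Step 3. The zero set slows down below the speed \(1/\nu\).}
Let \(\rho_*\in(1,\rho]\) be the supremum of the radii up to which the following
holds for \(r\geq1\). The domain of \(\phi\) is bounded by the line
\(t+\nu r=\bar\alpha\). The function \(\phi\) has the sign of \(t-\Gamma(r)\),
where \(\Gamma\in C^1\), \(\Gamma(1)=0\) and \(\Gamma+\nu r<\bar\alpha\). The
values \(p,q\) of \(\phi_t,\phi_r\) on \(t=\Gamma(r)\) satisfy
\[
  p>0,\qquad |q|\leq\nu p .
\]
That \(\rho_*>1\) follows from the implicit function theorem. We have
\(\Gamma'=-q/p\). Put
\[
  \tau(r)=\Gamma(r)+\nu(r-1),\qquad \tau_-(r)=\Gamma(r)-(r-1).
\]
Then \(\tau'=\nu-q/p\geq0\), \(0\leq\tau\leq h^3\) and \(-6h\leq\tau_-\leq0\).

Let \(G\) be the supremum of \(|\nabla\phi|\) for \(1\leq r\leq\rho_*\). Incoming
rays above \(\Gamma\) and outgoing rays below \(\Gamma\) can be traced back to
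\(r=1\) without crossing \(\Gamma\). So \(R\) above \(\Gamma\) and \(S\) below
\(\Gamma\) are bounded by \(C+ChG\). These two quantities determine \(p\) and
\(q\). The remaining Riemann variables are transported from \(\Gamma\) or from
\(r=1\), and so they obey a bound of the same form. Hence \(G\leq C\), and
\begin{equation}\label{eq:pq}
  p+q/\nu=1+f(\tau)+O(h),\qquad p-q=1-g(\tau_-)+O(h).
\end{equation}
It follows that \(q\geq-Ch\) and \(1/2\leq p\leq C\). Since
\(\Theta(p-q)-(p+q/\nu)=\frac{1+\nu}{1-\nu}(p-q/\nu)\), we also get
\begin{equation}\label{eq:key}
  \Theta\bigl(1-g(\tau_-)\bigr)-1-f(\tau)
  =\frac{1+\nu}{\nu(1-\nu)}\,p\,\tau'+O(h).
\end{equation}
In particular \(f(\tau)\leq\Theta-1+Ch\), so that \(\tau(\rho_*)<h^3\) by
\eqref{eq:f}.

There are no zeros of \(\phi\) off \(\Gamma\) at \(r=\rho_*\). Above \(\Gamma\)
we have \(R\geq1/2\), so \(\phi\) increases along outgoing rays. For
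\(t+r\leq1\) we have \(\phi=\phi^-<0\). Between the line \(t+r=1\) and \(\Gamma\)
we have \(S=1+O(\sqrt h)\), so \(\phi\) decreases along incoming rays.

Suppose that \(\rho_*=1+3h\). Since \(0\leq\tau\leq h^3\), there is
\(r_1\in[1,1+h^2]\) with \(\tau'(r_1)\leq h\). There \(|\tau_-|\leq2h^2\), so
\(g(\tau_-)\leq Ch\), and \eqref{eq:key} gives
\[
  f(\tau(r_1))\geq\Theta-1-Ch .
\]
At \(r=1+3h\) we have \(\tau_-\in[-6h,-2h]\), and \(f(\tau)\) has not decreased.
By \eqref{eq:g}, the left side of \eqref{eq:key} is then at most
\(-C^{-1}\sqrt h+Ch\), while the right side is at least \(-Ch\). This is
impossible for small \(h\). The case \(\rho_*=\rho<1+3h\) is excluded by
\eqref{eq:stop}, because \(p\geq1/2\), \(q\geq-Ch\) and \(\beta\geq\nu/4\).

Hence \(\rho_*<\rho\). All the properties defining \(\rho_*\), except
\(q\leq\nu p\), persist slightly beyond \(\rho_*\). Therefore \(q/p=\nu\) at
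\(\rho_*\), and \(q/p>\nu\) at radii arbitrarily close to \(\rho_*\). Finally,
\(\tau'(\rho_*)=0\) and \eqref{eq:key} give
\(f(\tau(\rho_*))\geq\Theta-1-C\sqrt h\geq1/2\). Thus \(\tau(\rho_*)>3h^4\).

\medskip
\noindent\emph{Step 4. A trapped ray.}
The values \(n(\theta)\) with \(c'(\theta)>0\) accumulate at \(\nu\) from above.
So we can find \(r_2\in(\rho_*,\rho)\), as close to \(\rho_*\) as we wish, and
\(\theta_*\) such that
\[
  (q/p)(r_2)=n(\theta_*),\qquad c'(\theta_*)>0 .
\]
We take \(r_2\) so close that \(\tau(r_2)>3h^4\), and that the sign of \(\phi\)
and the bounds on \(\nabla\phi\), \(S\) and \(p\) from Step 3 persist slightly
beyond \(r_2\), with constants changed by at most a factor \(2\).

Choose \(\theta_1<\theta_*<\theta_2\) with \(c'>0\) on \([\theta_1,\theta_2]\).
There are \(\eta>0\) and a neighborhood \(U\) of \((\Gamma(r_2),r_2)\) in which,
for large \(M\),
\[
  \partial_t\phi_M\geq\frac18,\qquad
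  n(\theta_2)+\eta\leq\frac{\partial_r\phi_M}{\partial_t\phi_M}
  \leq n(\theta_1)-\eta .
\]
Since \(\partial_-\phi_M=\partial_r\phi_M-n(u)\partial_t\phi_M\), we have in
\(U\)
\begin{equation}\label{eq:trap}
  \partial_-\phi_M\leq-\eta/8\ \text{ where }u\leq\theta_1,\qquad
  \partial_-\phi_M>0\ \text{ where }u=\theta_2 .
\end{equation}
Let \(\gamma^M\) be the incoming ray through the point of \(U\cap\{r=r_2\}\) at
which \(u=\theta_1\). Fix \(\ell>0\) so small that \(\gamma^M\) stays in \(U\)
for \(|r-r_2|\leq\ell\) and all large \(M\).

When \(r\) decreases from \(r_2\), \eqref{eq:trap} prevents \(u\) from leaving
\([\theta_1,\theta_2]\) along \(\gamma^M\). Consequently, for some \(\eta'>0\)
independent of \(M\),
\begin{equation}\label{eq:gain}
  \omega=M\frac{c'(u)}{c(u)}\partial_r\phi_M\geq\eta'M
  \qquad\text{on }\gamma^M\cap\{r_2-\ell\leq r\leq r_2\}.
\end{equation}
When \(r\) increases from \(r_2\) to \(r_3=r_2+\ell\), \(\phi_M\) decreases along
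\(\gamma^M\) at rate at least \(\eta/8\). Hence \(\gamma^M\) converges on
\([r_2,r_3]\) to the line \(t+r=\xi\), where
\(\xi=\Gamma(r_2)+r_2\in[1,1+4h]\).

The quantity \(t+\nu r\) is nonincreasing along incoming rays. Thus \(\gamma^M\)
starts from the axis at a time \(\alpha_M\geq\nu+\tau(r_2)-o(1)\). For large
\(M\),
\begin{equation}\label{eq:foot}
  \nu+2h^4\leq\alpha_M\leq\bar\alpha .
\end{equation}

\medskip
\noindent\emph{Step 5. Continuation to \(r=\infty\).}
Let \(\psi\) solve \(\Delta\psi=\psi_{tt}\) in \(\{r\geq r_2,\ t+r\leq\xi\}\),
with the same Cauchy data as \(\phi\) on \(r=r_2\). Then \(\psi=\phi\) for
\(r\leq r_3\), and \(\psi=\phi^-\) for \(t+r\leq1\). Also
\(|\nabla\psi|\leq C\) by \eqref{eq:max}.

We show that \(\psi<0\) for \(r>r_2\). By \eqref{eq:neg}, only the strip
\(1\leq t+r\leq\xi\), of width at most \(4h\), has to be considered. Trace the
outgoing ray through a point of this strip back to \(t+r=1\) or to \(r=r_2\).
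Using \eqref{eq:Sminus}, we find \(h_0>0\), independent of \(h\), such that
\(S\geq1/2\) in the strip for \(r\leq1+h_0\). There \(\psi\) decreases strictly
along incoming rays, and \(\psi\leq0\) on \(r=r_2\). For \(r\geq1+h_0\), we have
\(\psi\leq\phi^-(1-r,r)+Ch\), which is negative for small \(h\) by
\eqref{eq:neg}. We now fix \(h\), and allow constants to depend on it.

The function \(\psi\) is constant for \(t+r\leq-2\), and its Riemann variables
satisfy
\[
  \partial_-(r^{3/2}R)=\tfrac32r^{1/2}S,\qquad
  \partial_+(r^{3/2}S)=\tfrac32r^{1/2}R .
\]
Let \(F(r)\) be the supremum of \(r^{3/2}|R|\) over radii up to \(r\). Outgoing
rays have length at most \(2\) in \(-2\leq t+r\leq\xi\). So the second equation
gives \(r^{3/2}|S|\leq CF/r\) for large \(r\), and the first gives
\(F\leq C+C\int F r^{-2}\,dr\). Hence \(|R|\leq Cr^{-3/2}\). Fix \(x_0\geq10\) so
large that
\begin{equation}\label{eq:x0}
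  4x_0\sup_{r\geq x_0}|R|+3/x_0\leq\eps_1/2 .
\end{equation}

Choose \(\delta>0\) with \(\psi\leq-2\delta\) for \(r_3\leq r\leq2x_0\). Let
\(\rho_M'\leq2x_0\) be the supremum of the radii up to which \(\phi_M\) exists
in \(\Omega_{\alpha_M}\) and satisfies \(\phi_M\leq-\delta\) for \(r\geq r_3\).
Condition \eqref{eq:C} holds up to \(\rho_M'\), so Lemma \ref{lem:energy}
applies. Every limit solves the second equation of \eqref{eq:limit} for
\(r\geq r_3\), and therefore equals \(\psi\). It follows that \(\rho_M'=2x_0\)
for large \(M\), and that \(\phi_M\to\psi\) in \(C^1\) for
\(r_3\leq r\leq2x_0\). By \eqref{eq:x0}, Corollary \ref{cor:far} applies to
\(u=M\phi_M\) between \(\gamma_{-2}\) and \(\gamma^M\), with \(\theta=-M/2\) and
\(\mu\geq M/4\). So \(u\) exists in all of \(\Omega_{\alpha_M}\), and
\[
  |u|\leq CM,\qquad |R|+|S|\leq CM(1+r)^{-3/2}.
\]
Moreover, outgoing rays have bounded length between \(\gamma_{-2}\) and
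\(\gamma^M\).

It remains to estimate \(\omega=bR-bS\) on \(\gamma^M\). For \(r\geq2x_0\) we
have \(|\omega|\leq Cr^{-3/2}\). For \(r\leq2x_0\), \eqref{eq:C} and
\(c\beta\leq1/2\) give \(R\geq0\) where \(|\phi_M|\leq\kappa_M\), and
\eqref{eq:kappa} gives \(|bR|\leq C\) elsewhere. Together with \eqref{eq:bS},
this shows that \(\int\omega\,dr\geq-C\) on every piece of \(\gamma^M\). By
\eqref{eq:gain}, the integral over the whole ray is at least
\(\eta'\ell M-C\).

Finally, put \(A(t)=Ma(\alpha_M+h^4t)\) and \(L=3h^{-4}\). By \eqref{eq:foot},
\(A'\) is supported in \([-L,-1]\). The equation and the integral
\(\int\omega\,dr\) are invariant under this translation and dilation. Hence
\(A\) is the required block for all large \(M\) in our subsequence.
\end{proof}

\subsection{Gluing of the blocks and estimates for \(R\) and \(S\)}

Let \(M_1\leq M_2\leq\cdots\) be elements of \(\mathcal M\), to be chosen later,
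and put \(M_0=0\). The \(i\)-th \emph{cycle} consists of the following blocks, in
this order:
\begin{enumerate}
\item at most \(C\log M_i\) blocks from Lemma \ref{lem:step}, which together lead
from \(\lambda M_{i-1}\) to \(-M_i/2\) and depend only on \((M_{i-1},M_i)\);
\item the block of Proposition \ref{prop:amp} with \(M=M_i\);
\item the constant block \(\lambda M_i\).
\end{enumerate}
Enumerate the blocks of all cycles as \(A_1,A_2,\dots\), and let \(A_0=0\).
Denote their gains by \(\Lambda_j\). The blocks of the \(i\)-th cycle have size
\(N_j=C_0M_i\), where \(C_0\) is a large constant, and we put \(N_0=N_1\). Define
\begin{equation}\label{eq:scales}
  \delta_0=t_0=1,\qquad
  \delta_{j+1}=\frac{\delta_j}{N_{j+1}^{10}\Lambda_j},\qquad
  t_{j+1}=t_j+L\delta_{j+1},\qquad \sigma_j=t_j-\delta_j .
\end{equation}
Then \(t_j\uparrow T<\infty\) and \(\sigma_0=0\). We take the axis data
\[
  A(t)=0\quad(t\leq1),\qquad
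  A(t)=A_j\Bigl(\frac{t-t_j}{\delta_j}\Bigr)\quad(t_{j-1}\leq t\leq t_j).
\]
This function is smooth on \((-\infty,T)\) and constant on each
\([\sigma_j,t_j]\).

Let \(O_j\) be the outgoing ray from \((\sigma_j,0)\). It meets \(\gamma_{t_j}\)
at a radius \(x_j\in[\delta_j/2,\delta_j/(2\nu)]\), and \(u\) is constant in the
triangle that they bound. By Proposition \ref{prop:side}, in the triangle bounded
by \(O_{j-1}\) and \(\gamma_{t_j}\) the solution is exactly the rescaled solution
of the block \(A_j\). For \(j\geq1\), let \(D_j\) be the part of
\(\bigcup_J\Omega_{t_J}\) between \(O_j\) and \(O_{j-1}\). Let \(D_0\) be the
part before \(O_0\).

\begin{proposition}\label{prop:glue}
The solution exists in \(\Omega_{t_J}\) for every \(J\). In \(D_j\),
\begin{equation}\label{eq:RSbound}
  |u|+r(|R|+|S|)\leq CN_j .
\end{equation}
An incoming ray starting after \(t_j\) crosses \(O_j\) at a radius in
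\([x_j,2x_j]\). If \(j\geq1\), its piece in \(D_j\) satisfies
\begin{equation}\label{eq:shift}
  \int\omega\,dr\geq\log\Lambda_j-\log N_j-2 .
\end{equation}
\end{proposition}

\begin{proof}
Fix \(J\). We prove by descending induction on \(j<J\) that the piece of \(O_j\)
between \(\gamma_{t_j}\) and \(\gamma_{t_J}\) satisfies
\begin{equation}\label{eq:ind}
  \text{length}\leq2N_{j+1}\delta_{j+1},\qquad
  |R|\leq2N_{j+1}\delta_{j+1}^{1/2}x_j^{-3/2}.
\end{equation}
For \(j=J-1\), this follows from (B1) and (B2) for \(A_J\).

Assume \eqref{eq:ind}. We apply Lemma \ref{lem:thin} in \(D_j\) with
\(\gamma=\gamma_{t_j}\), \(\gamma'=\gamma_{t_J}\) and initial radius \(x_j\). By
(B1) and (B3), we may take \(N=N_j\) and \(\Lambda=N_j\Lambda_j\). Since
\(R_\gamma=0\) at \(x_j\), \eqref{eq:scales} and \eqref{eq:ind} show that the
left side of \eqref{eq:thin-hyp} is at most
\[
  2N_{j+1}\Bigl(\frac{\delta_{j+1}}{x_j}\Bigr)^{1/2}
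  +2N_{j+1}^5\Lambda_j\frac{\delta_{j+1}}{x_j}\leq7N_{j+1}^{-4}\leq\eps_0 .
\]
The lemma and (B1) give \eqref{eq:RSbound}. Now let \(j\geq1\). On the piece of
\(O_{j-1}\) between \(\gamma_{t_j}\) and \(\gamma_{t_J}\), they also give
\[
  \text{length}\leq4N_{j+1}^2\Lambda_j\delta_{j+1}\leq\delta_j,\qquad
  |R|\leq\bigl(N_j\delta_j^{1/2}+x_j^{1/2}\bigr)x_{j-1}^{-3/2}.
\]
Between \(\gamma_{t_{j-1}}\) and \(\gamma_{t_j}\) we use (B1) and (B2) for
\(A_j\). This proves \eqref{eq:ind} for \(j-1\). All these bounds are a priori
estimates, so existence follows from Proposition \ref{prop:side}.

The statement about the radius follows from \eqref{eq:ind}. On \(\gamma_{t_j}\),
\(\omega\) vanishes for \(r\leq x_j\). For the solution of the block \(A_j\), the
integral of \(|\omega|\) over \(r\geq x_{j-1}/\delta_j\) is at most
\(CN_j(x_{j-1}/\delta_j)^{-1/2}\leq1\), by (B1). Its integral of \(\omega\) over
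the whole ray \(\gamma_0\) is at least \(\log\Lambda_j-\log N_j\), by (B3). The
last assertion of Lemma \ref{lem:thin} now gives \eqref{eq:shift}.
\end{proof}

\subsection{Estimates for higher derivatives}

Put \(R_k=\partial_+^kR\). By \eqref{eq:comm},
\[
  \partial_-R_{k+1}=\partial_+(\partial_-R_k)-\omega(R_{k+1}-\partial_-R_k).
\]
The derivatives \(\partial_+u\) and \(\partial_+S\) are expressed through
\(u,r,R,S\). So induction shows that, for \(k\geq1\),
\begin{equation}\label{eq:Rk}
  \partial_-R_k=-\Bigl(\frac3{2r}+bS+k\omega\Bigr)R_k+F_k .
\end{equation}
Here \(F_k\) is a polynomial in \(1/r,S,R_0,\dots,R_{k-1}\), with coefficients
that are smooth functions of \(u\). It is homogeneous of weight \(k+2\) if
\(1/r\) and \(S\) have weight \(1\) and \(R_l\) has weight \(l+1\). Hence
\(P_k=r^{k+1}R_k\) satisfies
\begin{equation}\label{eq:Pk}
  r\partial_-P_k=\Bigl(k-\frac12-kr\omega-rbS\Bigr)P_k
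  +G_k(u,rS,P_0,\dots,P_{k-1}),
\end{equation}
where \(G_k\) is a polynomial in its last \(k+1\) arguments. This is a
triangular system of ordinary differential equations along each incoming ray.

Let \(\mathcal D_i\) be the union of the sets \(D_j\) belonging to the \(i\)-th
cycle, and let \(\Lambda\) be the gain of its amplifying block. Consider an
incoming ray that starts in a later cycle. It crosses \(\mathcal D_i\) from a
radius \(r'\) to a radius \(r''\). The cycle has \(O(\log M_i)\) blocks, and all
their other gains are bounded. So \eqref{eq:scales} and Proposition
\ref{prop:glue} give
\[
  \log\frac{r''}{r'}\leq\log\Lambda+C\log^2M_i,\qquad
  \int_{r'}^{r''}\omega\,dr\geq\log\Lambda-C\log^2M_i .
\]
By \eqref{eq:bS}, the homogeneous part of \eqref{eq:Pk} multiplies \(P_k\) across
\(\mathcal D_i\) by at most
\begin{equation}\label{eq:contraction}
\begin{aligned}
  C\Bigl(\frac{r''}{r'}\Bigr)^{k-1/2}
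  \exp\Bigl(-k\int_{r'}^{r''}\omega\,dr\Bigr)
  &\leq\Lambda^{-1/2}e^{Ck\log^2M_i}\\
  &\leq\exp\Bigl(-\frac{M_i}{2C}+Ck\log^2M_i\Bigr).
\end{aligned}
\end{equation}
This is at most \(1/2\) as soon as \(M_i\geq M(k)\), for some \(M(k)\).

Within a single cycle, crude bounds suffice. In \(D_j\cap\Omega_{t_j}\), the
solution is a rescaled block solution on a compact set, and \(P_k\) is scale
invariant. In the rest of \(\mathcal D_i\), the coefficients of \eqref{eq:Pk} and
the range of \(\log r\) are bounded in terms of \(k\) and \(M_i\), by
\eqref{eq:RSbound} and \eqref{eq:scales}. Only finitely many pairs
\((M_{i-1},M_i)\) are possible for a given value of \(M_i\). Thus there are
functions \(K_k\geq1\) on \(\mathcal M\) and exponents \(m_k\), independent of
the choice of the sequence \((M_i)\), with the following property. Put
\[
  Q_{k,i}=1+\sup_{\mathcal D_i}|P_k|,\qquad
  H_{k,i}=K_k(M_i)\Bigl(\sum_{l<k}Q_{l,i}\Bigr)^{m_k}.
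\]
Then \(Q_{0,i}\leq K_0(M_i)\). For \(k\geq1\), fix an incoming ray, and let
\(y_i\) be the value of \(|P_k|\) where it leaves \(\mathcal D_i\). Put \(y_i=0\)
if the ray does not meet \(\mathcal D_i\). Then
\begin{align}
  |P_k|&\leq K_k(M_i)\,y_{i+1}+H_{k,i}
  &&\text{on the ray in }\mathcal D_i,\label{eq:rec1}\\
  y_i&\leq\tfrac12y_{i+1}+H_{k,i}
  &&\text{if }M_i\geq M(k).\label{eq:rec2}
\end{align}

We now let \(M_i\to\infty\) so slowly that
\[
  \log K_k(M_i)=o(i)\qquad\text{for every fixed }k .
\]
This is achieved by repeating each element of \(\mathcal M\) sufficiently many
times. We claim that, for every \(k\), all \(Q_{k,i}\) are finite and
\begin{equation}\label{eq:subexp}
  \log Q_{k,i}=o(i)\qquad(i\to\infty).
\end{equation}
This is true for \(k=0\). If it holds for all smaller indices, then
\(\log H_{k,i}=o(i)\). For large \(i\), iteration of \eqref{eq:rec2} gives
\[
  y_i\leq\sum_{l\geq0}2^{-l}H_{k,i+l}=e^{o(i)},
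\]
uniformly over all rays. Now \eqref{eq:rec1} gives \eqref{eq:subexp}. It also
gives the finiteness of the remaining finitely many \(Q_{k,i}\).

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Consider the solution constructed above on
\(\bigcup_J\Omega_{t_J}\cap\{t\geq0\}\). Its section \(t=0\) is a ball of radius
at most \(T/\nu\). This section lies in \(D_0\), and \(u=0\) in
\(\Omega_{t_0}\). It therefore suffices to bound the derivatives of \(u\) in
\[
  D=(D_0\setminus\Omega_{t_0})\cap\{r\leq T/\nu\},
\]
where \(r\geq1/2\).

Since \(Q_{k,1}<\infty\), every \(R_k\) is bounded on \(O_0\) outside
\(\Omega_{t_0}\). By \eqref{eq:RSbound}, \eqref{eq:Rk} and induction on \(k\),
every \(R_k\) is bounded in \(D\). The functions \(S_k=\partial_-^kS\) satisfy a
triangular system of the same form along outgoing rays, with coefficients
depending on \(u,1/r,R\) and the lower \(S_l\). They vanish on
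\(\gamma_{t_0}\), so they are bounded in \(D\) as well. By \eqref{eq:RS} and
\eqref{eq:comm}, each derivative of \(u\) of order \(k+1\) is a polynomial in
\(1/r\) and \(R_l,S_l\), \(l\leq k\), with coefficients smooth in \(u\).

Thus the initial data have bounded derivatives of all orders on the ball. They
extend to radial functions in \(C_0^\infty(\R^4)\). In the \(i\)-th cycle,
\(u(t,0)=A(t)\) takes the values \(-M_i/2\) and \(\lambda M_i\). This proves (i).

For (ii), take \(M_i=M\) for all \(i\), where
\(M\geq\max_{1\leq l\leq k}M(l)\). Then \(u\) is bounded by \eqref{eq:RSbound}.
By \eqref{eq:rec1} and \eqref{eq:rec2}, \(Q_{l,i}\) is bounded in \(i\) for
\(l\leq k\). As before, the derivatives of \(u\) up to order \(k+1\) are bounded
at \(t=0\), so the data extend to \(H^{k+1}\times H^k\). The function \(u(t,0)\)
takes the values \(-M/2\) and \(\lambda M\) in every cycle.
\end{proof}

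\begin{proof}[Proof of Theorem \ref{thm:main}]
If \(c\) is constant, the equation is linear and all smooth solutions are global.
Let \(c\) be nonconstant. Let \(u\) be the solution in Theorem
\ref{thm:cone}\,(i), with extended data \(v_0,v_1\in C_0^\infty(\R^4)\). Write
\(x=(x',x'')\in\R^4\times\R^{d-4}\), and choose
\(\chi\in C_0^\infty(\R^{d-4})\) with \(\chi=1\) for \(|x''|\leq c^*T+1\). If
\(d=4\), this factor is omitted. Let \(U\) be the solution given by Proposition
\ref{prop:local} for the data \(v_0(x')\chi(x'')\) and \(v_1(x')\chi(x'')\).

Suppose that \(T^*>T\). The difference \(w=U(t,x)-u(t,x')\) satisfies
\[
  w_{tt}-c(u)^2\Delta w=\bigl(c(U)^2-c(u)^2\bigr)\Delta U
\]
in the region
\[
  t\geq0,\qquad (t,|x'|)\in\Omega_{t_J},\qquad |x''|\leq c^*(T-t)+1,
\]
and it has zero initial data there. The lateral boundary of this region is
characteristic or spacelike for the speed \(c(u)\). The local energy estimate
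therefore gives \(w=0\). Hence \(U(t,0)=u(t,0)\) for all \(t<T\), which
contradicts the continuity of \(U\) at \((T,0)\). Thus \(T^*\leq T\), and
\eqref{eq:blowup} follows from Proposition \ref{prop:local}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A}
S.~Alinhac, \emph{An example of blowup at infinity for a quasilinear wave
equation}, Ast\'erisque \textbf{284} (2003), 1--91.

\bibitem{CIP}
M.~Cadiot, A.~D.~Ionescu and S.~Palasek, \emph{Finite-time blow-up for the
real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{C}
D.~Christodoulou, \emph{The instability of naked singularities in the
gravitational collapse of a scalar field}, Ann. of Math. \textbf{149} (1999),
183--217.

\bibitem{CMZ}
D.~C\'ordoba, L.~Mart\'{\i}nez-Zoroa and F.~Zheng, \emph{Finite time
singularities to the 3D incompressible Euler equations for solutions in
\(C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2\)}, arXiv:2308.12197.

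\bibitem{DWY}
B.~Ding, I.~Witt and H.~Yin, \emph{Blowup of classical solutions for a class of
3-D quasilinear wave equations with small initial data}, arXiv:1303.4225.

\bibitem{GHZ}
R.~T.~Glassey, J.~K.~Hunter and Y.~Zheng, \emph{Singularities of a variational
wave equation}, J. Differential Equations \textbf{129} (1996), 49--78.

\bibitem{GHZ2}
R.~T.~Glassey, J.~K.~Hunter and Y.~Zheng, \emph{Singularities and oscillations
in a nonlinear variational wave equation}, in: Singularities and Oscillations,
IMA Vol. Math. Appl. 91, Springer, 1997, 37--60.

\bibitem{H}
L.~H\"ormander, \emph{On the fully nonlinear Cauchy problem with small data.
II}, in: Microlocal Analysis and Nonlinear Waves, IMA Vol. Math. Appl. 30,
Springer, 1991, 51--81.

\bibitem{HKM}
T.~J.~R.~Hughes, T.~Kato and J.~E.~Marsden, \emph{Well-posed quasi-linear
second-order hyperbolic systems with applications to nonlinear elastodynamics
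and general relativity}, Arch. Rational Mech. Anal. \textbf{63} (1977),
273--294.

\bibitem{Li}
T.~Li, \emph{Controllability and Observability for Quasilinear Hyperbolic
Systems}, AIMS Ser. Appl. Math. 3, 2010.

\bibitem{L1}
H.~Lindblad, \emph{Global solutions of nonlinear wave equations}, Comm. Pure
Appl. Math. \textbf{45} (1992), 1063--1096.

\bibitem{L2}
H.~Lindblad, \emph{Global solutions of quasilinear wave equations}, Amer. J.
Math. \textbf{130} (2008), 115--157.

\bibitem{SWZ}
F.~Shao, D.~Wei and Z.~Zhang, \emph{On blow-up for the supercritical defocusing
nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{Sp}
J.~Speck, \emph{Finite-time degeneration of hyperbolicity without blowup for
quasilinear wave equations}, Anal. PDE \textbf{10} (2017), 2001--2030.

\bibitem{S1}
Y.~Sugiyama, \emph{Large data global well-posedness for a one-dimensional
quasilinear wave equation}, arXiv:2605.01814.

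\bibitem{S2}
Y.~Sugiyama, \emph{Formation of singularities for a family of one-dimensional
quasilinear wave equations beyond the variational case}, arXiv:2606.23605.

\bibitem{T}
M.~E.~Taylor, \emph{Pseudodifferential Operators and Nonlinear PDE}, Progress in
Mathematics 100, Birkh\"auser, 1991.

\bibitem{Y}
D.~Yu, \emph{Global existence for a scalar quasilinear wave equation in two
space dimensions beyond the cubic null condition}, arXiv:2609.14908.

\end{thebibliography}

\end{document}
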